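\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\overline{\mathcal C}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\title[Critical phase solutions of polynomial growth]
{Entire solutions of polynomial growth for the\\ special Lagrangian equation with critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
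\begin{abstract}
For every $n\ge3$, we construct infinitely many nonpolynomial entire solutions of the special Lagrangian equation with phase $(n-2)\pi/2$ that have polynomial growth. Their gradient maps are proper and have pairwise different degrees. The solutions are attached to regular polytopes and to products of two of them, as $\operatorname{Re}z^k$ is attached to the regular $k$-gon. For a regular polytope, we compute the order of growth from a Neumann eigenvalue.
\end{abstract}
\maketitle

\section{Introduction}

We study entire solutions of the special Lagrangian equation with critical phase,
\begin{equation}\label{eq:slag}
\Theta(D^2u)\coloneqq\sum_{i=1}^n\arctan\lambda_i(D^2u)=\frac{n-2}{2}\pi
\qquad\text{in }\R^n.
\end{equation}
The gradient graph of a solution is calibrated, and hence volume minimizing, by Harvey--Lawson \cite{HL}. Yuan \cite{Yuan} showed that for every larger phase all entire solutions are quadratic. At the critical phase this remains true for solutions of quadratic growth, by Warren--Yuan \cite{WaY} for $n=3$ and Wang--Yuan \cite{WY} for all $n\ge3$.

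We prove that rigidity fails for infinitely many solutions of polynomial growth.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and let $k\ge3$ be odd. Then \eqref{eq:slag} has a nonpolynomial solution $u\in C^\infty(\R^n)$ such that, for some constants $C$ and $N$,
\begin{equation}\label{eq:growth}
|x|\le|Du(x)|\le C|x|^N\qquad\text{for }|x|\ge1,
\end{equation}
and the proper map $Du:\R^n\to\R^n$ has degree $1-k(n-1)$.
\end{theorem}

The degree is unchanged by rigid motions, by the rescalings $r^{-2}u(rx)$, and by adding affine functions. Different values of $k$ therefore give different solutions.

Theorem~\ref{thm:main} is a case of a more precise statement. The symmetry group $W$ of a regular polytope $P$ centered at $0$ is an irreducible reflection group. Let $\{\alpha_i\cdot x>0,\ 1\le i\le n\}$ be a chamber, numbered so that the vertex of $P$ in its closure lies on every wall but the first. Let $\mu$ be the first nonzero Neumann eigenvalue of the spherical simplex
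\[
\{p\in\mathbb S^{n-1}:\ \alpha_1\cdot p<0,\ \ \alpha_i\cdot p>0\text{ for }i\ge2\},
\]
and define $\beta>0$ by $\beta(\beta+n-2)=\mu$. For a product of two regular polytopes, where segments are allowed as factors, $W$ denotes the product of the two groups.

\begin{theorem}\label{thm:polytope}
Let $n\ge3$. Let $P\subset\R^n$ be a regular polytope or a product of two regular polytopes, centered at $0$ and with $V$ vertices. Then \eqref{eq:slag} has a smooth $W$-invariant solution $u$ satisfying \eqref{eq:growth} and $\deg Du=1-V$. If $P\ne-P$, then $u$ is not a polynomial. If $P$ is regular, then $1<\beta<2$ and
\begin{equation}\label{eq:order}
\lim_{|x|\to\infty}\frac{\log|Du(x)|}{\log|x|}=\frac1{\beta-1}.
\end{equation}
\end{theorem}

For the regular $k$-gon in the plane, $\beta=k/(k-1)$, and \eqref{eq:order} is the growth of the harmonic polynomial $\operatorname{Re}z^k$. For the tetrahedron, $\mu$ is the first Neumann eigenvalue of the spherical triangle with angles $\pi/2$, $\pi/3$, $2\pi/3$.

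In dimension three, \eqref{eq:slag} is the equation $\sigma_2(D^2u)=1$ with $\Delta u>0$. Warren \cite{Warren} found a nonquadratic entire solution, which grows exponentially. Tsai--Tsui--Wang \cite{TTW} gave further explicit solutions of exponential growth for $n=3$, and entire solutions for all subcritical phases. For $n\ge4$, the existence of a nonquadratic entire solution of \eqref{eq:slag} was conjectured by Yuan \cite{Yuan} and recently proved by Li \cite{Li}. That paper constructs one solution in each dimension, with the symmetry of the cross-polytope, and gives no upper bound for its growth. To our knowledge, no nonquadratic solution was known to have polynomial growth in any dimension $n\ge3$. Theorem~\ref{thm:main} shows that the Liouville theorems of \cite{WaY,WY} do not extend to polynomial growth. After adding dummy variables, it also gives nonpolynomial solutions of $\sigma_2(D^2u)=1$ with polynomial growth in every dimension $n\ge3$.

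We do not determine the least possible order of growth of a nonquadratic solution. It is at least $2$ by \cite{WY}, and at most $\beta/(\beta-1)$, with $P$ the simplex, by Theorem~\ref{thm:polytope}. We expect the second value to be the right one, as it is for $n=2$, but we have not proved this.

We take three ideas from \cite{Li}: to impose a reflection symmetry, to use the degree of the gradient map, and to rescale $x$ and $p=Du$ separately, controlling the limit by the height bound of De Lellis--Minter--Skorobogatova \cite{DMS}. The rest of the argument is different. We solve an obstacle problem whose wells are the vertices of $P$. Its gradient graph over one chamber covers an explicit cone $\cD$ exactly once, so the limits are single-valued harmonic functions. We descend from the largest scale and stop as soon as the graph is no longer nearly vertical. Hence no classification of tangent cones is needed. For a product, the ratio of the two factors is chosen by a shooting argument, and a minimal surface argument keeps either factor from collapsing.

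Section~\ref{sec:obstacle} treats the obstacle problem and the shooting. Section~\ref{sec:limits} studies the rescaled limits and derives estimates that are uniform in the scale. The theorems are proved in Section~\ref{sec:proof}. Appendix~\ref{app:eigen} identifies the exponent $\beta$.

\section{An obstacle problem with prescribed degree}\label{sec:obstacle}

Fix $P$ and $W$ as in Theorem~\ref{thm:polytope}. Constants may depend on $P$. Let $\alpha_1,\dots,\alpha_n$ be unit simple roots and $\omega_1,\dots,\omega_n$ the dual basis. Set
\[
H_i\coloneqq\alpha_i^\perp,\qquad \cC\coloneqq\{x:\alpha_i\cdot x>0\text{ for all }i\}.
\]
Put $M\coloneqq\{1\}$ in the regular case and $M\coloneqq\{1,2\}$ in the product case. We number the roots so that the vertex of $P$ in $\bC$ is a positive combination of the $\omega_i$, $i\in M$. For a product, $\alpha_1$ belongs to the first factor and $\alpha_2$ to the second.

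We use the following standard facts \cite{Hum}. The cone $\bC$ is a fundamental domain, and the stabilizer of a point of $\bC$ is generated by the simple reflections that fix it. We have $\alpha_i\cdot\alpha_j\le0$ for $i\ne j$. Finally, $\omega_i\cdot\omega_j>0$ if $i,j$ belong to the same factor, and $\omega_i\cdot\omega_j=0$ otherwise. A $W$-invariant $C^1$ function satisfies $Du(0)=0$ and $Du(H_i)\subset H_i$. For $I\subset\{1,\dots,n\}$, define the \emph{orthant}
\[
O_I\coloneqq\{p:\ \alpha_i\cdot p<0\text{ for }i\in I,\ \ \alpha_i\cdot p>0\text{ for }i\notin I\},
\qquad\text{and set}\quad \cD\coloneqq\bigcup_{\varnothing\ne I\subset M}O_I .
\]

The set $\cK\coloneqq\{A:\Theta(A)\ge(n-2)\pi/2\}$ is convex \cite[Lemma 2.1]{Yuan}. For $A\in\cK$ the sum of any two of the angles $\arctan\lambda_i$ is positive, so
\begin{equation}\label{eq:pair}
\lambda_i(A)+\lambda_j(A)>0\qquad\forall i\ne j.
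\end{equation}
A \emph{subsolution} is an upper semicontinuous function $w$ with $D^2w\in\cK$ in the viscosity sense. Maxima of subsolutions are subsolutions. Since $\cK$ is convex, so are convex combinations and mollifications.

For large $t$ and a unit vector $a\in\bC$, let $u_{t,a}$ be the largest subsolution on $\R^n$ lying below
\[
\psi_a(x)\coloneqq\frac t2\dist(x,Wa)^2 .
\]
For $u=u_{t,a}$ and $R>0$, set
\[
\Omega(R)\coloneqq\{|Du|\le R\}\setminus\bigcup_{b\in Wa}\overline B_{R/t}(b),
\qquad \rho(R)\coloneqq\sup_{\Omega(R)}|x|.
\]
Let $\Sigma(R)$ be the graph of $p=Du(x)$ over $\Omega(R)$, and let $\nabla$ be its tangential gradient. We orient $\Sigma(R)$ so that the Jacobian of the projection to $p$ is
\[
J_p\coloneqq-\det D^2u\big/\sqrt{\det(I+(D^2u)^2)} .
\]

The goal of this section is the next proposition.

\begin{proposition}\label{prop:obstacle}
There are $\ell,\eps_0,C_0>0$ and, for each large $t$, a point $a=a(t)$, such that $u=u_{t,a}$ has the following properties for $0<R\le\ell t$.
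\begin{enumerate}
\item $\Omega(R)$ is a compact subset of $B_3$. It is open in $\{|Du|\le R\}$ and contains $\{|Du|\le R\}\cap B_{1/2}$. Near $\Omega(R)\cup B_{1/2}$, $u$ is a smooth solution of \eqref{eq:slag}.
\item The degree of $Du$ on $\Omega(R)$ is $1-V$. At $p\in B_R\setminus\bigcup_iH_i$, its degree on $\Omega(R)\cap\cC$ is $-\mathbf 1_{\cD}(p)$.
\item Let $i\in M$ and $p\in\bC\cap H_i\cap B_R$. Then $u(x)-p\cdot x$ attains its minimum over $\bC\cap H_i$, and every minimizer $x$ satisfies $x\in\Omega(R)$ and $Du(x)=p$.
\item If $\rho(R)\le R$, then $|\Sigma(R)|\le C_0R^n$ and, for $0<r<1$,
\[
\int_{\Sigma(rR)}\bigl(1-J_p+|\nabla x|^2\bigr)\le C_0(1-r)^{-2}\rho(R)^2R^{n-2}.
\]
\item If $\rho(R)<\eps_0R$, then $\Omega(R/4)$ lies in the component of $\Omega(R)$ that contains $0$.
\end{enumerate}
\end{proposition}

Its proof rests on two lemmas.

\begin{lemma}\label{lem:envelope}
For large $t$, the function $u=u_{t,a}$ has the following properties.
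\begin{enumerate}
\item It is $W$-invariant and $C^{1,1}$, with $-tI\le D^2u\le tI$. It is a smooth solution of \eqref{eq:slag} on $\{u<\psi_a\}$, and $x\cdot Du\ge t|x|/2$ for $|x|\ge3$.
\item $|Du_{t,a}-Du_{t,a'}|\le Ct|a-a'|^{1/2}$ on $\overline B_3$.
\item For each $\delta>0$ there is $\sigma>0$ with the following property. If distinct points of $Wa$ are at distance at least $\delta$ and $t\ge t(\delta)$, then $u=\frac t2|x-b|^2$ on $B_\sigma(b)$ for all $b\in Wa$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The function $q\coloneqq t(\frac38|x|^2-2)$ is a subsolution, and
\begin{equation}\label{eq:q}
q+\tfrac t{10}|x|\le\tfrac t2(|x|-1)^2\le\psi_a=\tfrac t2(|x|^2+1)-t\max_{b\in Wa}b\cdot x\le\tfrac t2(|x|^2+1).
\end{equation}
By Perron's method, $u$ exists, $u\ge q$, and $u$ is $W$-invariant. Since $\psi_a-\frac t2|x|^2$ is concave, $\frac12(u(x+z)+u(x-z))-\frac t2|z|^2$ is a subsolution below $\psi_a$ for each $z$. It is therefore below $u$, which gives $D^2u\le tI$. Then $D^2u\ge-tI$ by \eqref{eq:pair}. On $\{u<\psi_a\}$, $u$ is a viscosity solution, hence smooth \cite{WY}. Finally, by \eqref{eq:q},
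\[
x\cdot Du(x)\ge u(2x)-u(x)-\tfrac t2|x|^2\ge\tfrac t2(|x|^2-5).
\]

(ii) We may assume $\tau\coloneqq10|a-a'|\le1$. Since $|\psi_a-\psi_{a'}|\le t|a-a'||x|$, \eqref{eq:q} gives $(1-\tau)u_{t,a}+\tau q\le\psi_{a'}$. The left side is a subsolution, so it is below $u_{t,a'}$. By symmetry, $|u_{t,a}-u_{t,a'}|\le Ct|a-a'|$ on $B_4$. Now interpolate with the Hessian bound.

(iii) Let $f\in C^1$ be given by $f(r)=r^2/2$ for $r\le2\sigma$ and $f'(r)=2\sigma(2\sigma/r)^{1/n}$ for $r\ge2\sigma$. Put $z\coloneqq(1+\sigma)a$ and
\[
w(x)\coloneqq f(|x-z|)+\sigma a\cdot(x-z)+\sigma^2/2 .
\]
Then $w$ is $3\sigma$-Lipschitz, and $w\le\frac12|x-a|^2$ with equality on $B_\sigma(a)$. For $b\in Wa\setminus\{a\}$ we have $a\cdot(b-a)\le-\delta^2/2$. So for small $\sigma$,
\[
w(b)\le C\sigma^{1+1/n}-\tfrac12\sigma\delta^2\le-\tfrac14\sigma\delta^2,
\qquad
w(x)\le-\tfrac14\sigma\delta^2+3\sigma|x-b|\le\tfrac12|x-b|^2 .
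\]
Hence $tw\le\psi_a$. Where $|x-z|>2\sigma$, the eigenvalues of $tD^2w$ are $m,\dots,m,-m/n$, and $m\ge c(\sigma)t$ on $B_4$. The phase there is
\[
\tfrac{n-2}2\pi+\arctan(n/m)-(n-1)\arctan(1/m),
\]
which exceeds $(n-2)\pi/2$ for large $t$. Thus $tw$ is a subsolution on $B_4$. For small $\sigma$ we have $tw<q$ outside $B_3$. So $\max\{tw,q\}$ is a subsolution below $\psi_a$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:alternating}
Let $g:\bC\to\R^n$ be Lipschitz, with $g(\bC\cap H_i)\subset H_i$ for all $i$. Let $U$ be bounded and relatively open in $\bC$, with $|g|>R$ on its relative boundary. Let $d_I$ be the degree of $g$ on $U\cap\cC$ at the points of $O_I\cap B_R$. Then $\sum_I(-1)^{|I|}d_I$ equals $1$ if $0\in U$, and $0$ otherwise.
\end{lemma}
\begin{proof}
In $B_R$, the push-forward of the current $[U\cap\cC]$ under $g$ is $\sum_Id_I[O_I]$. Take boundaries and compare the parts that lie in $H_n$. This shows that, for $n\notin I$, the difference $d_I-d_{I\cup\{n\}}$ is the degree of $g:U\cap H_n\to H_n$ on the corresponding orthant of $H_n$. This restriction satisfies the same hypotheses in one dimension less. After $n$ steps, the alternating sum is the number of points in $U\cap\{0\}$.
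\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstacle}]
\emph{Step 1. The range of $a$, and properties \textup{(i)--(iv)}.}

In the regular case, take $a=\omega_1/|\omega_1|$. In the product case, let $a_s$ be the unit vector in the direction of $(1-s)\omega_1+s\omega_2$. By Lemma~\ref{lem:envelope}(iii), there is $\sigma_0<1/2$ such that, for $e\in\{0,1\}$, we have $u_{t,a_e}=\frac t2|x-a_e|^2$ on $\overline B_{\sigma_0}(a_e)$, and this ball meets only mirrors through $a_e$. By Lemma~\ref{lem:envelope}(ii), there are $0<s_0<s_1<1$, independent of $t$, with
\begin{equation}\label{eq:ends}
|a_{s_e}-a_e|<\sigma_0/2,\qquad
|Du_{t,a_{s_e}}-t(x-a_e)|\le t\sigma_0/2\quad\text{on }\overline B_{\sigma_0}(a_e).
\end{equation}
We allow $a=a_s$ with $s\in[s_0,s_1]$.

In both cases $Wa$ has $V$ points. Fix $\sigma<1/2$ such that, for all allowed $a$ and all $b\in Wa$, we have $u=\frac t2|x-b|^2$ on $B_\sigma(b)$, and this ball meets only mirrors through $b$. Then $B_\sigma(a)$ is the only such ball that meets $\bC$. Fix $\ell<\sigma$, with $\ell<\sigma_0/2$ in the product case. For $R\le\ell t$ we then have
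\[
\Omega(R)=\{|Du|\le R\}\setminus\bigcup_{b\in Wa}B_\sigma(b).
\]

At a point where $u=\psi_a$, we have $Du=t(x-b)$ for some $b\in Wa$. Such a point is not in $\Omega(R)$. It is not in $B_{1/2}$ either, because $|Du|\le t|x|$. With Lemma~\ref{lem:envelope}(i), this proves (i).

The linear homotopy from $Du$ to $tx$ preserves each $H_i$ and has norm at least $t/2$ on $\partial B_3$. So at $p\in B_R\setminus\bigcup_iH_i$, the degree of $Du$ is $1$ on $B_3$ and $\mathbf 1_{\cC}(p)$ on $B_3\cap\cC$. Each of the $V$ balls $B_\sigma(b)$ contributes $1$ to the first degree. The set $B_\sigma(a)\cap\cC$ contributes $\mathbf 1_{\cC\cup\cD}(p)$ to the second. Subtracting gives (ii).

In (iii), a minimizer $x$ exists because $u\ge q$. Let $L$ be the span of the smallest face of $\bC$ containing $x$. Then $Du(x)\in L$ by symmetry, and $Du(x)-p\perp L$ by minimality. Since $x+\tau p\in\bC\cap H_i$ for $\tau>0$,
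\[
0\le(Du(x)-p)\cdot p=-|Du(x)-p|^2 .
\]
So $Du(x)=p$. The wall $\bC\cap H_i$ misses the balls $B_\sigma(b)$, and hence $x\in\Omega(R)$.

The graph $\Sigma(\ell t)$ is minimal, has area at most $Ct^n$, and has no boundary in $\{|p|<\ell t\}$. The monotonicity formula gives the area bound in (iv). The coordinates $x_i$ are harmonic on $\Sigma(R)$, so Caccioppoli's inequality with a cutoff function of $p$ bounds $\int|\nabla x|^2$ as claimed. It remains to note that $0\le1-J_p\le C|\nabla x|^2$. Indeed, the angles $\phi_i\coloneqq\pi/2-\arctan\lambda_i\in(0,\pi)$ have sum $\pi$, and
\[
J_p=-\prod_i\cos\phi_i,\qquad|\nabla x|^2=\sum_i\sin^2\phi_i .
\]
If $|\nabla x|$ is small, then exactly one $\phi_i$ is near $\pi$, so $J_p\ge\prod_i\cos^2\phi_i\ge1-|\nabla x|^2$. Otherwise the inequality is trivial.

\emph{Step 2. Multiplicities.}

A \emph{piece} at level $R$ is a relatively open and closed subset $Z$ of $\Omega(R)\cap\bC$. Let $m_Z(O)$ be minus the degree of $Du$ on $Z\cap\cC$ at the points of $O\cap B_R$, for an orthant $O$. These integers are additive in $Z$. They do not change when $Z$ is intersected with $\Omega(R')$ for $R'<R$.

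Suppose $\rho(R)<\eps_0R$. By the area formula and (iv), the graph over $Z$ has area
\[
m_Z(O)\,|O\cap B_{R/2}|+E,\qquad |E|\le C\eps_0^2R^n,
\]
above $O\cap B_{R/2}$. Its area above $B_{R/2}\cap\bigcup_iH_i$ is at most $C\eps_0^2R^n$. For small $\eps_0$ it follows that $m_Z\ge0$. Applying this also to the complement of $Z$, and using (ii), we get
\begin{equation}\label{eq:m-range}
0\le m_Z\le\mathbf 1_{\cD}.
\end{equation}
The graph over $WZ$ is minimal and has no boundary in $\{|p|<R\}$. If it has a point with $|p|\le R/4$, then its area above $B_{R/2}$ is at least $|B_{R/4}|$. After decreasing $\eps_0$, we conclude that
\begin{equation}\label{eq:m-zero}
m_Z\equiv0\quad\Longrightarrow\quad Z\cap\Omega(R/4)=\varnothing .
\end{equation}
Lemma~\ref{lem:alternating} and \eqref{eq:m-range} show that a piece containing $0$ satisfies
\begin{equation}\label{eq:euler}
\begin{aligned}
m_Z(O_{\{1\}})&=1&&\text{in the regular case},\\
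m_Z(O_{\{1\}})+m_Z(O_{\{2\}})-m_Z(O_{\{1,2\}})&=1&&\text{in the product case}.
\end{aligned}
\end{equation}

\emph{Step 3. The choice of $a$, and property \textup{(v)}.}

We claim that $a$ can be chosen so that $m_Z=\mathbf 1_{\cD}$ for every piece $Z\ni0$ at every level with $\rho(R)<\eps_0R$. This implies (v). Indeed, a point of $\Omega(R)\cap\bC$ outside the component of $0$ lies in the complement of some piece $Z\ni0$. That complement has multiplicity zero, so it misses $\Omega(R/4)$ by \eqref{eq:m-zero}.

In the regular case the claim is \eqref{eq:euler}. In the product case, fix $t>3/(\eps_0\ell)$. For $i=1,2$, let $E_i$ be the set of $s\in[s_0,s_1]$ for which there are a level $R\le\ell t$ with $\rho(R)<\eps_0R$ and a piece $Z\ni0$ with $m_Z(O_{\{i\}})=0$.

The sets $E_i$ are open. To see this, enclose $Z$ and its complementary piece in disjoint small neighborhoods. By Lemma~\ref{lem:envelope}(ii), for nearby $s$ the set $\Omega(R)\cap\bC$ stays in their union, the inequality $\rho(R)<\eps_0R$ persists, and the degrees are unchanged.

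The sets $E_i$ are disjoint. Otherwise we intersect the two pieces at the lower of the two levels. By \eqref{eq:m-range} and additivity, we obtain a piece $Z\ni0$ with $m_Z(O_{\{1\}})=m_Z(O_{\{2\}})=0$. This contradicts \eqref{eq:euler}.

Finally, let $s=s_0$ and $R=\ell t$, so that $\rho(R)\le3<\eps_0R$. By \eqref{eq:ends}, $|Du|>R$ on $\partial B_{\sigma_0}(a_0)$, and on $B_{\sigma_0}(a_0)\cap\cC$ the map $Du$ has the same degree as $t(x-a_0)$. At the points of $O_{\{2\}}$ this degree is $0$, while the removed ball around $a_{s_0}$ contributes $1$. Hence the piece inside $B_{\sigma_0}(a_0)$ has multiplicity $1$ on $O_{\{2\}}$. Its complement contains $0$ and has multiplicity $0$ there. Thus $s_0\in E_2$, and in the same way $s_1\in E_1$.

Since $[s_0,s_1]$ is connected, some $s$ lies in neither set. For $a=a_s$, the claim follows from \eqref{eq:m-range} and \eqref{eq:euler}.
\end{proof}

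\section{The rescaled limits}\label{sec:limits}

From now on, $\Omega(R)$ and $\rho(R)$ refer to the functions $u_{t,a(t)}$ of Proposition~\ref{prop:obstacle}, and $R\le\ell t$. The constants in the next statement do not depend on $t$ or $R$.

\begin{proposition}\label{prop:scales}
\begin{enumerate}
\item There are $\theta\in(0,1)$ and $\eps>0$ such that $\rho(R)\le\eps R$ implies $\rho(\theta R)\le\rho(R)/2$.
\item For each $K\ge1$ there are $c(K),\eps(K)>0$ with the following property. If $\rho(R)\le\eps(K)R$, $\rho(R)<1/2$ and $\rho(R)\le K\rho(R/2)$, then $B_{c(K)\rho(R)}\subset\Omega(R)$.
\end{enumerate}
\end{proposition}

We argue by compactness, using the following height bound. It is the Euclidean case of \cite[Theorem 3.2]{DMS}.

\begin{theorem}[De Lellis--Minter--Skorobogatova]\label{thm:height}
Let $T$ be an area-minimizing integral $n$-current without boundary in the ball of radius $7\sqrt n$ about $0$ in $\R^n_x\times\R^n_p$. Assume that the part of $T$ in $\{|p|<2\}$ projects onto $B_2$ with multiplicity $Q\ge1$ and has mass at most $(Q+\frac12)|B_2|$. Let $\Xi\subset\R^n$ be a nonempty set of at most $N$ points, and suppose
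\[
E\coloneqq\int_{\{|p|<2\}}\dist(x,\Xi)^2\,d\|T\|\le1 .
\]
Then $\dist(x,\Xi)\le C(n,Q,N)E^{1/2}$ on $\spt T\cap\{|p|<1\}$.
\end{theorem}

A \emph{blow-down sequence} is a sequence of parameters $t_j$ and levels $R_j\le\ell t_j$ such that $\rho_j\coloneqq\rho(R_j)$ satisfies $\eps_j\coloneqq\rho_j/R_j\to0$. With $u_j\coloneqq u_{t_j,a(t_j)}$, we put
\begin{gather*}
v_j(y)\coloneqq\frac{u_j(\rho_jy)-u_j(0)}{R_j\rho_j},\qquad
\Omega_j(r)\coloneqq\rho_j^{-1}\Omega(rR_j)\subset\overline B_1,\\
\Sigma_j\coloneqq R_j^{-1}\Sigma(R_j)=\{(\eps_jy,Dv_j(y)):y\in\Omega_j(1)\}.
\end{gather*}
For fixed $r\in(0,1]$ and large $j$, parts (iv) and (v) of Proposition~\ref{prop:obstacle} apply at the level $rR_j$.

\begin{lemma}\label{lem:limit}
Along a subsequence of any blow-down sequence, there are harmonic functions $h_O$ on $O\cap B_1$, one for each orthant $O\subset\cD$, whose gradients $X_O\coloneqq Dh_O$ satisfy the following.
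\begin{enumerate}
\item For large $j$, each $p$ in a given compact subset of $O\cap B_1$ has exactly one preimage $X_j(p)\in\Omega_j(1)\cap\bC$ under $Dv_j$. Locally smoothly, $X_j\to X_O$ and $v_j\circ X_j\to p\cdot X_O-h_O$.
\item $X_O$ extends continuously to $\overline O\cap B_1$, with values in $\bC$. If $y_j\in\Omega_j(1)\cap\bC$ and $(y_j,Dv_j(y_j))\to(y,p)$ with $|p|<1$, then $p\in\overline O$ and $y=X_O(p)$ for some $O\subset\cD$.
\item $X_O(0)=0$, $h_O(0)=0$, and $\min_{\bC\cap H_i}v_j\to0$ for $i\in M$.
\item If $X_O(p_0)=0$ at some $p_0\in\overline O\cap B_1$ with $\alpha_i\cdot p_0\ne0$, then $\omega_i\cdot X_O\equiv0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that, for fixed $r\le1$ and large $j$,
\begin{equation}\label{eq:osc}
|v_j|\le Cr\qquad\text{on }\Omega_j(r/8).
\end{equation}
By Proposition~\ref{prop:obstacle}(v), $\Omega_j(r/8)$ lies in the component $Z$ of $\Omega_j(r/2)$ containing $0$. The intrinsic balls of radius $r/8$ in $\Sigma_j$ with centers over $Z$ lie in $\{|p|\le r\}$. Each has area at least $|B_{r/8}|$, since $\Sigma_j$ is minimal. The total area in $\{|p|\le r\}$ is at most $C_0r^n$, so boundedly many balls of radius $r/4$ cover the graph over $Z$. Each of its points is therefore joined to the origin by a path in $\Sigma_j$ of length at most $Cr$. Along the path, $d(y\cdot p-v_j)=y\cdot dp$ and $|y|\le1$. This proves \eqref{eq:osc}.

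Next we localize. Let $p_0\in B_1$, and let $W_0$ be generated by the simple reflections that fix $p_0$. Let $B\Subset B_1$ be a ball centered at $p_0$ that meets $H_i$ only if $p_0\in H_i$. Denote by $\Sigma_j(B)$ the part of $\Sigma_j$ where $y\in W_0\bC$ and $p\in B$. The boundary of $W_0\bC$ lies in mirrors $wH_i$ with $w\in W_0$ and $p_0\notin H_i$. The map $Dv_j$ preserves these mirrors, and they miss $B$. So $\Sigma_j(B)$ is a calibrated submanifold without boundary in $\R^n\times B$. It projects to $B$ with a constant multiplicity $Q$, independent of $j$ by Proposition~\ref{prop:obstacle}(ii). By Proposition~\ref{prop:obstacle}(iv),
\begin{equation}\label{eq:area}
|\Sigma_j(B)\cap\{p\in A\}|=Q|A|+O(\eps_j^2)\qquad\text{for all Borel sets }A\subset B.
\end{equation}
If $p_0\notin\overline{\cD}$, then $Q=0$. In that case $\Sigma_j(B)$ has no points near $p_0$ for large $j$, by monotonicity.

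(i) If $p_0\in O\subset\cD$, then $W_0$ is trivial and $Q=1$. By Allard's theorem \cite[\S24]{Simon}, near $p_0$ the whole of $\Sigma_j(B)$ is a graph $x=\eps_jX_j(p)$ that tends smoothly to a plane. The components of $X_j$ are bounded harmonic functions on it, so they converge smoothly along a subsequence. We have $X_j=Dh_j$ with $h_j\coloneqq p\cdot X_j-v_j\circ X_j$. These functions are locally bounded by \eqref{eq:osc} and $|X_j|\le1$. Equation \eqref{eq:slag} gives $\Theta(\eps_jD^2h_j)\in\pi\mathbb Z$, and hence $\Theta(\eps_jD^2h_j)=0$. So the limit $h_O$ is harmonic.

(ii) For general $p_0\in\overline{\cD}$, part (i) describes $\Sigma_j(B)$ away from the mirrors. In the variables $(y,p)$, it converges there to the union of the \emph{sheets}
\[
X_{w,O}(p)\coloneqq wX_O(w^{-1}p),\qquad p\in wO\cap B,\quad w\in W_0,\quad O\subset\cD .
\]
By \eqref{eq:area}, thin neighborhoods of the mirrors carry little area. For $\varphi\in C_c^\infty(B)$, minimality gives $\Delta_{\Sigma_j}\varphi(p)=(\Delta\varphi)(p)+O(|\nabla x|^2)$. We may thus test the identities $\Delta_{\Sigma_j}y=0$ and $\Delta_{\Sigma_j}|y|^2=2|\nabla y|^2$ against $\varphi(p)$ and let $j\to\infty$. Extending the sheets by zero and using Fatou's lemma, we obtain in distributions on $B$
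\begin{equation}\label{eq:sums}
\Delta\sum X_{w,O}=0,\qquad
\Delta\sum|X_{w,O}|^2\ge2e,\qquad\text{where }e\coloneqq\sum|DX_{w,O}|^2\mathbf 1_{wO}.
\end{equation}
The same holds for any open and closed part of $\Sigma_j(B)$, with the sums taken over the sheets that it contains.

Since $\sum|X_{w,O}|^2$ is bounded, Jensen's formula shows that $r^{1-n}\int_{B_r(p_0)}e$ is integrable in $r$ near $0$. Therefore
\[
\delta(r)^2\coloneqq r^{2-n}\int_{B_{2r}(p_0)}e\longrightarrow0\qquad\text{as }r\to0 .
\]
Let $\Xi_r$ be the set of mean values of the sheets over the nonempty convex sets $wO\cap B_{2r}(p_0)$. It has at most $3|W|$ points. Dilate $\Sigma_j(B)$ by $1/r$ about $(0,p_0)$. For small $r$ and large $j$, Theorem~\ref{thm:height} applies with $\Xi=\eps_jr^{-1}\Xi_r$, by \eqref{eq:area}. With Poincar\'e's inequality on each sheet, it gives
\begin{equation}\label{eq:near}
\limsup_{j\to\infty}\ \sup_{\Sigma_j(B)\cap\{|p-p_0|<r\}}\dist(y,\Xi_r)\le C\delta(r).
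\end{equation}
So $X_O$ maps the connected set $O\cap B_r(p_0)$ into the $C\delta(r)$-neighborhood of $\Xi_r$, and its oscillation there is $O(\delta(r))$. Hence $X_O$ extends continuously. As $r\to0$, $\Xi_r$ tends to the set of points $wX_O(p_0)$ with $w\in W_0$ and $p_0\in\overline O$. By \eqref{eq:near}, a limit $y$ as in (ii) with $p=p_0$ is one of these points. Both $y$ and $X_O(p_0)$ lie in $\bC$, so $y=X_O(p_0)$.

(iii) For small $r$ and large $j$, the set $\Omega_j(r)$ lies in an arbitrarily small neighborhood of the finite set $\{wX_O(0)\}$, by (ii). By (i), $\Omega_j(r/4)$ has points close to each $X_O(0)$. These points are connected to $0$ within $\Omega_j(r)$, so $X_O(0)=0$. Next, $h_O(0)=0$ by (i) and \eqref{eq:osc}. By Proposition~\ref{prop:obstacle}(iii), a minimizer of $v_j$ on $\bC\cap H_i$ lies in $\Omega_j(r/8)$ for every $r$. The last claim then follows from \eqref{eq:osc}.

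(iv) Take $B$ small. By (ii), the points of $\Sigma_j(B)$ with $y$ near $0$ form an open and closed part for large $j$. Its sheets are the $X_{w,O'}$ with $X_{O'}(p_0)=0$. Since $W_0$ fixes $\omega_i$, each function $\omega_i\cdot X_{w,O'}$ is nonnegative. By \eqref{eq:sums}, their sum is harmonic in $B$. It tends to $0$ at $p_0$, so it vanishes. Thus $\omega_i\cdot X_O=0$ on $O\cap B$, and everywhere by analyticity.
\end{proof}

\begin{lemma}\label{lem:nozero}
In Lemma~\ref{lem:limit}, assume also that $\rho_j<1/2$. If $X_O\not\equiv0$, then $X_O(p)\ne0$ for all $p\in\overline O\cap B_1$ with $p\ne0$.
\end{lemma}
\begin{proof}
Suppose that $X_O$ vanishes at a point $p\ne0$. Then $\omega_i\cdot X_O\equiv0$ for some $i$, by Lemma~\ref{lem:limit}(iv). Since $X_O\in\bC$, the component of $X_O$ in the factor containing $\omega_i$ vanishes identically. This settles the regular case.

In the product case, write $p=(p',p'')$. By symmetry we may assume that $X_O=(X',0)$ with $X'\not\equiv0$. Then $h_O$ is a harmonic function of $p'$ alone. We derive a contradiction in each of two cases.

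\emph{Case 1: $\alpha_1\cdot p>0$ on $O$.} Then $O=O_{\{2\}}$. For $p\in B_1$ in the relative interior of $\bC\cap H_2$, let $y_j(p)$ minimize $v_j(y)-p\cdot y$ over $\bC\cap H_2$. Minimality gives
\[
(y_j(p)-y_j(\tilde p))\cdot(p-\tilde p)\ge0 .
\]
The only orthant of $\cD$ whose closure contains $p$ is $O$. So $y_j(p)\to X_O(p)$, by Proposition~\ref{prop:obstacle}(iii) and Lemma~\ref{lem:limit}(ii). Hence $h_O$ is convex in $p'$. Being harmonic, it is affine, and $X_O\equiv X_O(0)=0$, a contradiction.

\emph{Case 2: $\alpha_1\cdot p<0$ on $O$.} Choose $p\in O\cap B_1$ with $X'(p)\ne0$ and with the direction of $p'$ close to that of $-\omega_1$. Then $p'$ has negative inner product with every nonzero vector in the closed chamber of the first factor. So $h_O(rp)$ is nonincreasing in $r$, and $h_O(p)<0$. By Lemma~\ref{lem:limit}(iii), $h_O(rp)/r\to0$ as $r\to0$. Hence
\[
r^2\frac d{dr}\frac{h_O(rp)}r=rp\cdot X_O(rp)-h_O(rp)
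\]
is negative for some $r$. Thus $p\cdot X_O-h_O<-2c<0$ on some open subset of $O\cap B_1$. The matrix $D^2h_O$ is traceless, analytic and not identically zero, so it has rank at least two at some point of this subset. Take orthonormal coordinates in which the first two axes are eigenvectors with nonzero eigenvalues at this point. Let $\gamma$ be a small circle around the point, parallel to these axes. By Lemma~\ref{lem:limit}(i), the closed curves $\Gamma_j\coloneqq X_j(\gamma)\subset\cC$ have bounded length and satisfy, for large $j$,
\[
v_j\le-c\ \text{ on }\Gamma_j,\qquad
\Bigl|\int_{\Gamma_j}y_1\,dy_2\Bigr|\ge c'>0,\qquad
\sup_{\Gamma_j}|\alpha_2\cdot y|\to0 .
\]

We now argue as in Douglas's criterion for a connected minimal surface. Let $\Gamma_j^*$ be the reflection of $\Gamma_j$ in $H_2$. Let $T_j$ be a mass-minimizing integral $2$-current with boundary $\Gamma_j-\Gamma_j^*$. Comparison with the cylinder between the two curves gives $\mathbf M(T_j)\to0$.

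The support of $T_j$ lies in $\overline B_1$, where $v_j$ is smooth because $\rho_j<1/2$. By \eqref{eq:pair}, $D^2v_j$ has positive trace on every $2$-plane. Let $\zeta\ge0$ be smooth and nondecreasing, with support in $(-c,\infty)$. The first variation of $T_j$ along $\zeta(v_j)Dv_j$ gives
\[
0=\int\bigl(\zeta'(v_j)|\nabla^{T_j}v_j|^2+\zeta(v_j)\tr_{T_j}D^2v_j\bigr)\,d\|T_j\| .
\]
Hence $v_j\le-c$ on $\spt T_j$. By Lemma~\ref{lem:limit}(iii), $\spt T_j$ misses $W(\bC\cap H_2)$ for large $j$.

Let $U$ be the interior of $\widehat W\bC$, where $\widehat W$ is generated by the simple reflections other than the one in $H_2$. Then $\partial U\subset W(\bC\cap H_2)$, $\Gamma_j\subset U$ and $\Gamma_j^*\cap\overline U=\varnothing$. So the restriction of $T_j$ to $U$ has boundary $\Gamma_j$. By Stokes' theorem, $\mathbf M(T_j)\ge c'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scales}]
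(i) Otherwise there is a blow-down sequence with $\rho(R_j/j)>\rho_j/2$. By Lemma~\ref{lem:limit}(ii), some $X_O(0)$ is nonzero. This contradicts Lemma~\ref{lem:limit}(iii).

(ii) Otherwise there is a blow-down sequence with $\rho_j<1/2$, $\rho_j\le K\rho(R_j/2)$ and $B_{1/j}\not\subset\Omega_j(1)$. By Lemma~\ref{lem:limit}(ii), not all of the $X_O$ vanish identically. By Lemma~\ref{lem:nozero}, there is $c>0$ such that every nonzero $X_O$ satisfies $|X_O|\ge3c$ on $\overline O\cap\partial B_{1/2}$. We may also assume that one of them exceeds $3c$ in norm at a point of $O\cap B_{1/8}$. Then for large $j$,
\begin{equation}\label{eq:gap}
|y|\notin[c,2c]\qquad\text{whenever }y\in\Omega_j(1)\text{ and }|Dv_j(y)|=1/2 .
\end{equation}

Let $Z_j$ be the component of $\Omega_j(1/2)$ containing $0$, and let $U_j$ be the unbounded component of $\R^n\setminus Z_j$. Since $Z_j$ is compact and connected, $\partial U_j$ is connected, by the unicoherence of $\R^n$. Moreover $\partial U_j\subset Z_j$, and $|Dv_j|=1/2$ on $\partial U_j$. The set $Z_j$ contains $\Omega_j(1/8)$, and hence a point with $|y|>2c$. So $\partial U_j$ also contains such a point, and \eqref{eq:gap} gives $|y|>2c$ on all of $\partial U_j$. Thus $B_{2c}\subset\R^n\setminus U_j\subset\overline B_1$.

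On $\overline B_1$, the derivatives of $v_j$ solve the linearized equation. The maximum principle gives $|Dv_j|\le1/2$ on $\R^n\setminus U_j$. By Proposition~\ref{prop:obstacle}(i), $B_{2c}\subset\Omega_j(1)$, a contradiction.
\end{proof}

For regular $P$, the limits can be described more precisely.

\begin{lemma}\label{lem:rate}
Let $P$ be regular and put $\kappa\coloneqq\beta-1$. Then $0<\kappa<1$, and there is $K\ge6/\ell$ with the following property. For each $\eta>0$ there are $\theta_\eta\in(0,\frac12)$ and $\eps_\eta>0$ such that, if $\rho(R)\le\eps_\eta R$ and $\rho(R)\le K\rho(R/2)$, then
\[
\rho(\theta_\eta R)\le K\rho(\theta_\eta R/2),\qquad
\theta_\eta^{\kappa+\eta}\le\frac{\rho(\theta_\eta R)}{\rho(R)}\le\theta_\eta^{\kappa-\eta}.
\]
\end{lemma}
\begin{proof}
Here $\cD$ is a single orthant. Let $X=Dh$ be a limit from Lemma~\ref{lem:limit}. For $0<r<1$, put
\[
\hat\rho(r)\coloneqq\max_{\overline{\cD}\cap\overline B_r}|X|=\lim_j\frac{\rho(rR_j)}{\rho_j},
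\qquad
I(r)^2\coloneqq r^{-n}\int_{\cD\cap B_r}|X|^2 .
\]
By \eqref{eq:sums} with $p_0=0$ and the mean value inequality, $C^{-1}I(r)\le\hat\rho(r)\le CI(2r)$ for $r\le1/2$.

The function $h$ satisfies the Neumann condition on $\partial\cD$. Indeed, suppose $\alpha_i\cdot X(p_0)>0$ at a relatively interior point $p_0$ of the face $\overline{\cD}\cap H_i$. By Lemma~\ref{lem:limit}(ii), for large $j$ no point of $\Omega_j(1)\cap\partial\cC$ is mapped near $p_0$. The degree of $Dv_j$ on $\Omega_j(1)\cap\cC$ is then constant near $p_0$, contrary to Proposition~\ref{prop:obstacle}(ii).

We can therefore expand $h=\sum_{m\ge1}\phi_m$ in homogeneous Neumann harmonic functions of degrees $\beta=\beta_1<\beta_2<\cdots$. By orthogonality,
\[
I(r)^2=\sum_mc_m^2r^{2\beta_m-2},\qquad c_m^2\coloneqq\int_{\cD\cap B_1}|D\phi_m|^2,\qquad\sum_mc_m^2\le|B_1|.
\]

Nonzero limits exist. Since $|Du|\le t|x|$, we have $\rho(\ell t/2)\ge\ell/2$, and so
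\begin{equation}\label{eq:top}
\rho(\ell t)\le3\le(6/\ell)\,\rho(\ell t/2).
\end{equation}
Let $\phi_*$ be the first nonzero term in the expansion of one nonzero limit. Then $D\phi_*\in\bC$, because $D\phi_*$ is an $L^2$ limit of positive multiples of $X(r\,\cdot)$. By Lemma~\ref{lem:eigen}, $\phi_*$ has degree $\beta$, and $1<\beta<2$.

Now consider any limit with $\hat\rho(1/2)\ge1/K$. It satisfies $|X|\le1$ and $I(1)\ge c/K$. Any two vectors of $\bC$ satisfy $z\cdot z'\ge c|z||z'|$, and $D\phi_*\ne0$ almost everywhere. Hence
\[
c_1\ge c\int_{\cD\cap B_1}X\cdot D\phi_*\ge c\int_{\cD\cap B_1}|X||D\phi_*|\ge c(K)>0 .
\]
For $r\le r(K)$, it follows that $c_1r^\kappa\le I(r)\le2c_1r^\kappa$. So for small $r$, depending only on $K$,
\[
C_1^{-1}c_1r^\kappa\le\hat\rho(r)\le C_1c_1r^\kappa,
\]
with $C_1$ independent of $K$. Fix $K>\max\{2C_1^2,6/\ell\}$. For small $\theta_\eta$, every such limit satisfies
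\[
\hat\rho(\theta_\eta)<K\hat\rho(\theta_\eta/2),\qquad
\theta_\eta^{\kappa+\eta}<\hat\rho(\theta_\eta)<\theta_\eta^{\kappa-\eta}.
\]
If no $\eps_\eta$ existed, the counterexamples would form a blow-down sequence whose limit violates one of these inequalities.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:polytope}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
Fix $\eps_1\in(0,1)$ smaller than the constants $\eps$ and $\eps(4)$ of Proposition~\ref{prop:scales}. In the regular case, we also require $\eps_1\le\eps_{\eta_0}$, where $\eta_0\coloneqq(1-\kappa)/2$. Write $u_t\coloneqq u_{t,a(t)}$.

\emph{Step 1. We choose the scale.}

There is a level $R\le\ell t$ with $\rho(R)\ge\eps_1R$. If not, then $|x|\le\eps_1|Du_t(x)|$ on $\Omega(\ell t)$. So $D^2u_t(0)$ is invertible and $\Omega(R)$ shrinks to $0$ as $R\to0$. The degree of $Du_t$ on $\Omega(R)$ is then $\pm1$, whereas it equals $1-V\le-3$.

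Let $R_*$ be the supremum of such levels. Then $R_*\le3/\eps_1$. Since $\rho$ is nondecreasing, $\rho(R_*)=\eps_1R_*$, and $\rho(R)\le\eps_1R$ for $R_*\le R\le\ell t$. Iterating Proposition~\ref{prop:scales}(i), we find $\gamma>0$ such that
\begin{equation}\label{eq:decay}
\rho(R)\le2(R/R')^\gamma\rho(R')\qquad\text{for }R_*\le R\le R'\le\ell t .
\end{equation}
Taking $R'=\ell t$ shows that, for each fixed $L\ge1$,
\begin{equation}\label{eq:small}
\rho(LR_*)\to0\qquad\text{as }t\to\infty .
\end{equation}
In particular, $R_*\to0$. Define
\[
\tilde u_t(x)\coloneqq R_*^{-2}\bigl(u_t(R_*x)-u_t(0)\bigr),\qquad
\tilde\rho(L)\coloneqq\rho(LR_*)/R_* .
\]
Then $\tilde u_t$ is a smooth solution of \eqref{eq:slag} on $B_{1/(2R_*)}$. By \eqref{eq:decay} and Proposition~\ref{prop:obstacle}(i), for $1\le L\le\ell t/R_*$,
\begin{equation}\label{eq:two-sided}
\tfrac12\eps_1L^\gamma\le\tilde\rho(L)\le\eps_1L,\qquad
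\{|D\tilde u_t|\le L\}\cap B_{1/(2R_*)}\subset\overline B_{\tilde\rho(L)} .
\end{equation}

\emph{Step 2. We pass to the limit.}

Fix an integer $m\ge1$ and let $t$ be large. There is $L_m\in\{2^{m+1},\dots,2^{3m}\}$ with $\tilde\rho(L_m)\le4\tilde\rho(L_m/2)$. Otherwise $\tilde\rho(2^{3m})\ge4^{2m}\tilde\rho(1)=2^{4m}\eps_1$, contrary to \eqref{eq:two-sided}. By Proposition~\ref{prop:scales}(ii) and \eqref{eq:small},
\[
|D\tilde u_t|\le L_m\qquad\text{on }B_{c\tilde\rho(L_m)},
\]
where $c=c(4)$. Along a diagonal sequence $t\to\infty$, each $L_m$ is eventually constant and $\tilde\rho(L_m)\to r_m\ge\frac12\eps_12^{\gamma m}$.

The gradients are thus locally bounded. By \cite[Theorem 1.1]{WY}, a gradient bound for a solution of \eqref{eq:slag} gives an interior Hessian bound. The Evans--Krylov and Schauder estimates then show that a subsequence converges in $C^\infty_{\mathrm{loc}}(\R^n)$ to a $W$-invariant entire solution $u$. It satisfies
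\begin{equation}\label{eq:annuli}
|Du|\le L_m\ \text{ on }B_{cr_m},\qquad |Du|\ge L_m\ \text{ outside }\overline B_{r_m}.
\end{equation}
Since $L_m\le2^{3m}$, this gives the upper bound in \eqref{eq:growth} with $N=3/\gamma$. By \eqref{eq:two-sided}, $|Du(x)|\ge|x|/\eps_1$ for $|x|>\eps_1$, which gives the lower bound. The degrees in Proposition~\ref{prop:obstacle}(ii) pass to the limit. So $\deg Du=1-V$, and the degree of $Du$ on $\cC$ is $-\mathbf 1_{\cD}$.

\emph{Step 3. If $u$ is a polynomial, then $P=-P$.}

Let $u$ be a polynomial of degree $d$, with leading homogeneous part $U$. Then $d\ge3$, because $\deg Du\le-3$. The first inequality in \eqref{eq:annuli} gives $L_m\ge c'r_m^{d-1}$ for large $m$. The second, on $\partial B_{2r_m}$, then shows that $DU\ne0$ on the unit sphere. The linear homotopy from $Du$ to $DU$ is therefore proper, and it preserves each $H_i$. So the degree of $DU$ on $\cC$ is also $-\mathbf 1_{\cD}$.

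By \eqref{eq:pair}, any two eigenvalues of $D^2U$ have nonnegative sum. If $d$ were odd, then $D^2U(-x)=-D^2U(x)$, so all these sums would vanish. As $n\ge3$, this would force $D^2U=0$. Hence $U$ is even.

Let $w_0\in W$ map $\cC$ to $-\cC$. The isometry $-w_0$ preserves $\cC$ and $U$, and hence it preserves $\cD$. It permutes the simple roots within each factor, so it fixes $\alpha_i$ and $\omega_i$ for $i\in M$. Thus $-\omega_i\in W\omega_i$ for $i\in M$, which means that $P=-P$.

\emph{Step 4. We compute the order of growth when $P$ is regular.}

By \eqref{eq:top} and the choice of $\eps_1$, Lemma~\ref{lem:rate} with $\eta=\eta_0$ applies successively at all levels $\theta_{\eta_0}^m\ell t\ge R_*$. Hence, with constants independent of $t$,
\[
\tilde\rho(L)\le CL^{\kappa+\eta_0},\qquad\tilde\rho(L)\le K'\tilde\rho(L/2)
\qquad\text{for }2\le L\le\ell t/R_* .
\]
Since $\kappa+\eta_0<1$, the ratio $\tilde\rho(L)/L$ tends to $0$ as $L\to\infty$, uniformly in $t$.

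Now fix $\eta\in(0,\kappa)$. There is $L_\eta$, independent of $t$, such that $\tilde\rho(L)\le\min\{\eps_\eta,\eps(K')\}L$ for $L\ge L_\eta$. Lemma~\ref{lem:rate} with this $\eta$ applies successively at all levels $\theta_\eta^m\ell t\ge L_\eta R_*$. With \eqref{eq:two-sided}, we obtain
\[
c_\eta L^{\kappa-\eta}\le\tilde\rho(L)\le C_\eta L^{\kappa+\eta}\qquad\text{for }L_\eta\le L\le\ell t/R_* .
\]
For fixed $L\ge L_\eta$ and large $t$, Proposition~\ref{prop:scales}(ii) and \eqref{eq:small} give $|D\tilde u_t|\le L$ on $B_{c(K')\tilde\rho(L)}$. Letting $t\to\infty$, we conclude that
\[
|Du(x)|\le L\ \text{ if }|x|<c'_\eta L^{\kappa-\eta},\qquad
|Du(x)|\ge L\ \text{ if }|x|>C_\eta L^{\kappa+\eta}.
\]
Since $\eta$ is arbitrary, \eqref{eq:order} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be the product of a regular $k$-gon and a regular $(n-2)$-simplex. It has $k(n-1)$ vertices, and $P\ne-P$ because $k$ is odd. Apply Theorem~\ref{thm:polytope}.
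\end{proof}

\appendix
\section{The first Neumann eigenvalue of \texorpdfstring{$\cD$}{D}}\label{app:eigen}

Let $P$ be regular, so that $\cD=O_{\{1\}}$ is a convex simplicial cone. We use a variational principle for vector fields tangent to the boundary, an idea of Rohleder \cite{Ro} and Kennedy--Rohleder \cite{KR}.

\begin{lemma}\label{lem:eigen}
Let $\phi$ be a harmonic function on $\cD$ with zero Neumann data, homogeneous of degree $b>0$ and not identically zero. If $D\phi\in\bC$, then $b=\beta$ and $1<\beta<2$.
\end{lemma}
\begin{proof}
Let $d\gamma\coloneqq e^{-|p|^2/2}dp$. Let $\mathcal Y$ be the space of vector fields in $H^1(\cD,\gamma)$ that are tangent to the faces of $\cD$, and set
\[
\nu\coloneqq\min_{Y\in\mathcal Y\setminus\{0\}}\int|DY|^2\,d\gamma\Big/\int|Y|^2\,d\gamma .
\]
The minimum exists because $H^1(\cD,\gamma)$ embeds compactly in $L^2(\cD,\gamma)$. It is positive because $\mathcal Y$ contains no nonzero constant field.

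Let $\varphi$ be any Neumann harmonic function on $\cD$ that is homogeneous of degree $b'>0$. Since $\cD$ is convex, $\varphi$ is locally $H^2$ up to the boundary \cite[Theorem 3.2.1.3]{Gr}, so $D\varphi\in\mathcal Y$. We have $(\Delta-p\cdot D)D\varphi=-(b'-1)D\varphi$. On each open face, the tangential part of $D\varphi$ has zero normal derivative. The edges have zero capacity, so integration by parts gives
\begin{equation}\label{eq:weak}
\int D^2\varphi:DY\,d\gamma=(b'-1)\int D\varphi\cdot Y\,d\gamma\qquad\forall Y\in\mathcal Y .
\end{equation}
Taking $b'=\beta$ and $Y=D\varphi$ shows that $\nu\le\beta-1$.

Let $\Pi$ be the nearest point projection onto $\bC$. It maps each $H_i$ into itself. Indeed, the orthogonal projection onto $H_i$ preserves $\bC$, because $\alpha_i\cdot\alpha_j\le0$ for $j\ne i$, and it does not increase the distance to points of $H_i$. So if $Y\in\mathcal Y$, then $\Pi Y$ and $Y-\Pi Y$ belong to $\mathcal Y$. The map $\Pi$ is piecewise an orthogonal projection, so almost everywhere
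\[
|Y|^2=|\Pi Y|^2+|Y-\Pi Y|^2,\qquad|DY|^2=|D\Pi Y|^2+|D(Y-\Pi Y)|^2 .
\]
Hence, if $Y$ is a minimizer, then $\Pi Y$ is a minimizer or zero. The fields $\Pi Y$ and $\Pi(-Y)$ cannot both vanish, so there is a minimizer $Y_0$ with values in $\bC$.

Test the Euler--Lagrange equation of $Y_0$ with $D\phi$, and use \eqref{eq:weak} with $\varphi=\phi$ and $Y=Y_0$. This gives
\[
(b-1-\nu)\int D\phi\cdot Y_0\,d\gamma=0 .
\]
The integral is positive, because nonzero vectors of $\bC$ have positive inner product and $D\phi\ne0$ almost everywhere. So $b=1+\nu\le\beta$. Since $\beta$ is the least positive degree, $b=\beta=1+\nu>1$.

Finally, the field $Y(p)=p$ belongs to $\mathcal Y$ and has quotient $1$, so $\nu\le1$. If $\nu=1$, then $\Pi(p)$ is a minimizer or zero. It is nonzero near $\omega_2$ and vanishes near $-\omega_1$, and both points lie in $\overline{\cD}$. This is impossible, because minimizers are analytic in $\cD$. Thus $\beta<2$.
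\end{proof}

\end{document}
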